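\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathcal{F}}
\newcommand\G{\mathcal{G}}
\newcommand\eps{\varepsilon}
\newcommand\Area{\mathtt{Area}}
\newcommand\Action{\mathtt{Action}}
\newcommand\Wind{\mathtt{Wind}}
\newcommand\wind{\mathtt{wind}}
\newcommand\Ang{\mathtt{Ang}}
\newcommand\Var{\mathtt{Var}}
\newcommand\Minimax{\mathtt{Minimax}}

\begin{document}

\title[Minimax approach to trapezoidal peg problem]{A minimax approach to the trapezoidal peg problem}
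\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao proved that a Jordan curve made of two graphs with Lipschitz constant less than one inscribes a square. We show that a Jordan curve made of any two continuous graphs inscribes every isosceles trapezoid. This is the largest possible class of quadrilaterals. The same conclusion holds for all rectifiable curves, and more generally for all Liouville regular curves, in which Asano and Ike had found every rectangle.

We also give a sufficient condition in terms of winding numbers. It covers all curves of finite $2$-variation, a case which appears to be new even for squares. For an arbitrary Jordan curve and a prescribed ratio of the two bases, we obtain a set of shapes of positive measure. The existence proof is finite-dimensional, and uses neither Floer homology nor sheaves. The square peg problem for arbitrary curves remains open.
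\end{abstract}

\maketitle

\section{Introduction}

A \emph{Jordan curve} is a continuous injective map $\gamma \colon \R/\Z \to \R^2$. It \emph{inscribes} a quadrilateral if its image contains the vertices of a similar copy of that quadrilateral. Toeplitz \cite{toeplitz} asked whether every Jordan curve inscribes a square. Pak \cite{pak} observed that a quadrilateral inscribed both in the circle and in every triangle must be an isosceles trapezoid (we count rectangles among these). The strongest possible form of Toeplitz's question is therefore the following.

\begin{conjecture}[Trapezoidal peg problem]\label{tpp}
Every Jordan curve inscribes every isosceles trapezoid.
\end{conjecture}

We refer to \cite{survey} for the older literature. The results closest to ours are these.
\begin{itemize}
\item Tao \cite[Theorem 1.2]{tao} found a square on every Jordan curve formed by two graphs of Lipschitz constant less than $1$. Matschke noted that the argument also yields isosceles trapezoids, under a bound on the Lipschitz constant that depends on the shape \cite[Remark 3.10]{tao}. For squares, Rifford \cite{rifford} allowed the constant $1$, and Greene and Lobb \cite{gl-graphs} any constant less than $1+\sqrt2$.
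\item Greene and Lobb proved that smooth curves inscribe all rectangles \cite{gl-rect}, and indeed all cyclic quadrilaterals \cite{gl-cyclic}. By work of Matschke \cite{matschke}, Conjecture \ref{tpp} holds for convex curves and (using \cite{gl-cyclic}) for piecewise $C^1$ curves without cusps.
\item Following the Floer-theoretic work \cite{gl-floer}, Asano and Ike \cite{ai} used microlocal sheaves to find every rectangle in every \emph{Liouville regular} curve (Definition \ref{liouville} below); as recorded in \cite{ai2}, Guillermou obtained this independently. The class contains the rectifiable and the locally monotone curves \cite{ai}, the curves of finite $p$-variation with $p<2$ \cite{ai2, lipan}, and unions of two continuous graphs and boundaries of H\"older domains \cite{ai2}.
\item Barber \cite{barber} showed that a curve which is locally a Lipschitz graph inscribes those isosceles trapezoids whose diagonals meet at an angle below a threshold depending on the curve, and gave a conditional extension to rectifiable and locally monotone curves. He points out that the method of \cite{ai} relies on a monotonicity property which fails for trapezoids other than rectangles.
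\item Greene and Lobb \cite{gl-measure} showed that every Jordan curve inscribes a set of rectangles of positive measure.
\item The periodic problems posed in \cite{tao} were solved in \cite{hugelmeyer, sadr, valerio}.
\end{itemize}

Our first result removes the Lipschitz hypothesis from Tao's theorem while allowing every possible shape.

\begin{theorem}[Two continuous graphs]\label{graphs}
Let $f,g \colon [t_0,t_1] \to \R$ be continuous functions that agree at $t_0$ and $t_1$, with $f<g$ on $(t_0,t_1)$. Then the union of their graphs inscribes every isosceles trapezoid.
\end{theorem}

Up to rotation, circles and triangles have this form, so no other quadrilateral can be added to the conclusion.

The general theorem needs some definitions. Close up a path $\sigma$ by the chord from its final point to its initial point, and let $\wind_\sigma(x)$ be the winding number of the resulting loop about a point $x$ not on it. We put
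$$ \Wind(\sigma) \coloneqq \int |\wind_\sigma(x)|\, dx \in [0,\infty], \qquad \Area(\sigma) \coloneqq \int \wind_\sigma(x)\, dx, $$
where $dx$ is planar Lebesgue measure on the complement of the loop. The signed area $\Area(\sigma)$ will only be used for piecewise smooth $\sigma$.

\begin{definition}[Liouville regularity]\label{liouville}
A Jordan curve $\gamma$ is \emph{Liouville regular} if it is a uniform limit of smooth Jordan curves $\gamma_j$ such that
\begin{equation}\label{small}
\lim_{\delta \to 0}\ \limsup_{j \to \infty}\ \sup_{0 \leq t-s \leq \delta} |\Area(\gamma_j|_{[s,t]})| = 0.
\end{equation}
\end{definition}

The definition in \cite{ai, ai2} asks instead that the primitives of the $1$-form $y\,dx$ along the $\gamma_j$ converge uniformly. That implies \eqref{small}, since $-\Area(\sigma)$ and $\int_\sigma y\,dx$ differ by an integral over the chord. The converse follows from the Arzel\`a--Ascoli theorem.

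\begin{theorem}[Main theorem]\label{main}
A Jordan curve $\gamma$ inscribes every isosceles trapezoid if any one of the following holds.
\begin{itemize}
\item[(i)] $\gamma$ is Liouville regular.
\item[(ii)] $\sup_{0 \leq t-s \leq \delta} \Wind(\gamma|_{[s,t]}) \to 0$ as $\delta \to 0$.
\item[(iii)] $\gamma$ has finite $2$-variation. In particular, this applies if $\gamma$ is rectifiable, or H\"older continuous with exponent $1/2$.
\end{itemize}
\end{theorem}

For rectangles, part (i) is the theorem of Asano and Ike. Parts (ii) and (iii) appear to be new even for squares; at the exponent $p=2$, the paper \cite{ai2} treats those curves which lift to geometric rough paths. With no hypothesis on the curve we prove the following, which for $\mu=1$ is contained in \cite{gl-measure}.

\begin{theorem}[Arbitrary curves]\label{all}
Let $\gamma$ be any Jordan curve, let $\mu \geq 1$, and let $\nu_0>0$. Then for all $\nu$ in a subset of $(0,\nu_0]$ of positive measure, $\gamma$ inscribes the isosceles trapezoid with height $1$ and bases $\nu$ and $\nu/\mu$.
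\end{theorem}

We do not prove Conjecture \ref{tpp}, even for squares. Remark \ref{remains} describes what is left.

As in \cite{gl-floer, ai, barber}, we approximate $\gamma$ by smooth curves, and stop the inscribed trapezoids from shrinking to a point by controlling their \emph{action}. This combination of signed areas is a form of the conserved integral in \cite[Lemma 3.5]{tao}. The difficulty is to keep the action away from the values taken by degenerate trapezoids. To do so we regard the chords of a curve as orbits of a Dehn twist along it, and encode the twist in a generating function $S$, following Chaperon \cite{chaperon} and Viterbo \cite{viterbo}. Trapezoids then arise as critical points of
$$ S(z,\xi) - \mu S(w,\eta) - \frac{\nu}{2}|z-w|^2, $$
an expression reminiscent of the doubling of variables for viscosity solutions \cite{cl}. We bound a minimax value of this function from above by slowing the twist down in an interior disc. For the lower bound, we show that a small minimax value would let us carry a topological feature of $S(w,\cdot)$ from a point $w$ just outside the curve to a point just inside, where that feature cannot exist. This step is a hands-on counterpart of the morphisms of filtered sheaves used in \cite{ai}.

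Sections \ref{gen-sec} and \ref{minimax-sec} set up these tools, and Section \ref{proof-sec} proves Theorem \ref{main}(i). Section \ref{wind-sec} deduces the other two parts and Theorem \ref{graphs}. Theorem \ref{all} is proved in Section \ref{all-sec}.

\section{Notation}

We identify $\R^2$ with $\C$, and write $\langle u,v\rangle \coloneqq \operatorname{Re}(\overline{u}v)$ and $u \wedge v \coloneqq \langle iu,v \rangle$. Gradients of functions on $\C$ are viewed as complex numbers. The open and closed discs of centre $p$ and radius $r$ are $B(p,r)$ and $\overline{B}(p,r)$, and $|E|$ is the Lebesgue measure of a set $E$. A Jordan curve is \emph{smooth} if it is a smooth embedding after reparameterisation.

For $\mu \geq 1$ and $\nu>0$, a \emph{$(\mu,\nu)$-trapezoid} is a quadruple $(p_0,p_1,q_0,q_1) \in \C^4$ such that
\begin{equation}\label{trap}
i(p_1-p_0) = \mu\, i(q_1-q_0) = \nu(z-w), \qquad z \coloneqq \frac{p_0+p_1}{2}, \quad w \coloneqq \frac{q_0+q_1}{2}.
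\end{equation}
If $z=w$ then the four points coincide, and we call the quadruple \emph{degenerate}. Otherwise they are the vertices of an isosceles trapezoid with height $|z-w|$ and bases $\nu|z-w|$ and $\nu|z-w|/\mu$. Every similarity class of isosceles trapezoids corresponds to some pair $(\mu,\nu)$.

We will use the first variation formula for signed area. If a piecewise smooth path $\sigma \colon [0,T] \to \C$ depends smoothly on a parameter, a dot denotes the derivative in that parameter, and $z \coloneqq (\sigma(0)+\sigma(T))/2$, then
\begin{equation}\label{variation}
\bigl(\Area(\sigma)\bigr)^{\boldsymbol\cdot} = \int_0^T \dot\sigma \wedge \sigma'\, dt + \langle \dot z,\, i(\sigma(T)-\sigma(0)) \rangle .
\end{equation}
The last term is the contribution of the closing chord.

\section{A finite-dimensional action functional}\label{gen-sec}

By a \emph{Hamiltonian} we mean a smooth, compactly supported, non-negative function $h$ on $\C$. An \emph{orbit} of $h$ is a path $\sigma \colon [0,1] \to \C$ with $\sigma' = -i\nabla h(\sigma)$. Its \emph{midpoint} is $(\sigma(0)+\sigma(1))/2$, it is \emph{closed} if $\sigma(0)=\sigma(1)$, and its \emph{action} is
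$$ \Action_h(\sigma) \coloneqq \Area(\sigma) + \int_0^1 h(\sigma(t))\, dt. $$

\begin{example}\label{radial}
Let $h = g(A)$ with $A(\zeta) = \pi|\zeta-p|^2$. An orbit runs along a circle about $p$ through the anticlockwise angle $\vartheta = -2\pi g'(A)$, and has action
$$ g(A) + \frac{\vartheta - \sin\vartheta}{2\pi} A. $$
\end{example}

The next lemma is a version of Chaperon's construction \cite{chaperon}. We include a proof, as we need the pointwise inequality in (ii).

\begin{lemma}[Generating functions]\label{gen}
Let $\mathcal{H}$ be the convex hull of finitely many Hamiltonians, one of which is zero. There exist a finite-dimensional Euclidean space with an orthogonal splitting $V = V_+ \oplus V_-$, and smooth functions $S_h \colon \C \times V \to \R$ for $h \in \mathcal{H}$, with the following properties. Here $Q(\xi) \coloneqq |\xi_+|^2 - |\xi_-|^2$.
\begin{itemize}
\item[(i)] $S_0 = Q$. The function $S_h - Q$ has compact support, and it vanishes near $(z,0)$ if $h$ vanishes near $z$.
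\item[(ii)] $S_h - S_{\tilde h} \leq \max(h-\tilde h)$. In particular, $h \leq \tilde h$ implies $S_h \leq S_{\tilde h}$, and $Q \leq S_h \leq Q + \max h$.
\item[(iii)] The critical points $\xi$ of $S_h(z,\cdot)$ correspond bijectively to the orbits $\sigma$ of $h$ with midpoint $z$, and at such a point
$$ S_h(z,\xi) = \Action_h(\sigma), \qquad \nabla_z S_h(z,\xi) = i(\sigma(1)-\sigma(0)). $$
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi_h^t$ be the flow of $-i\nabla h$. Take an even integer $n$ so large that $\zeta \mapsto (\zeta + \phi_h^{1/n}(\zeta))/2$ is a diffeomorphism of $\C$ for all $h \in \mathcal{H}$. Each $m \in \C$ is then the average of the endpoints of a unique trajectory $\sigma \colon [0,1/n] \to \C$, and we set
$$ F_h(m) \coloneqq \Area(\sigma) + \int_0^{1/n} h(\sigma(t))\, dt. $$
This function vanishes outside the support of $h$. Along a trajectory we have $\dot\sigma \wedge \sigma' = -\langle \dot\sigma, \nabla h(\sigma) \rangle$. So when both $m$ and $h$ vary, \eqref{variation} shows that the derivative of $F_h(m)$ is
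$$ \langle \dot m,\, i(\sigma(1/n)-\sigma(0)) \rangle + \int_0^{1/n} \dot h(\sigma(t))\, dt. $$
Varying first $m$, and then $h$ along a segment in $\mathcal{H}$, we get
\begin{equation}\label{short}
\nabla F_h(m) = i(\sigma(1/n)-\sigma(0)), \qquad F_h - F_{\tilde h} \leq \frac1n \max(h-\tilde h).
\end{equation}

Now consider closed polygons with vertices $\zeta_0,\dots,\zeta_n$. Put $z \coloneqq (\zeta_0+\zeta_n)/2$ and $\xi_j \coloneqq \zeta_j - z$, so that $\xi$ ranges over $V \coloneqq \{ \xi \in \C^{n+1} : \xi_0+\xi_n = 0\}$. The signed area of the polygon is a quadratic form $Q(\xi)$. With $m_j \coloneqq (\zeta_{j-1}+\zeta_j)/2$, define
$$ P_h(z,\xi) \coloneqq \sum_{j=1}^n F_h(m_j). $$
As the number of sides is odd, the midpoints $z,m_1,\dots,m_n$ are also linear coordinates on the space of polygons. In these coordinates \eqref{variation} gives
$$ \nabla_{m_j}(Q+P_h) = \nabla F_h(m_j) - i(\zeta_j-\zeta_{j-1}), \qquad \nabla_z (Q+P_h) = i(\zeta_n-\zeta_0). $$
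By \eqref{short}, a polygon is critical for fixed $z$ exactly when $\zeta_j = \phi_h^{1/n}(\zeta_{j-1})$ for all $j$, that is, when $\zeta_j = \sigma(j/n)$ for an orbit $\sigma$. At such a polygon the $z$-gradient is the same in both coordinate systems, and the value of $Q+P_h$ is $\Action_h(\sigma)$ by additivity of signed area. Hence $Q+P_h$ satisfies (iii).

The case $h=0$ shows that $Q$ is non-degenerate, so it has the stated form for a suitable inner product on $V$. Finally, let $\chi \colon V \to [0,1]$ be smooth, compactly supported, and equal to $1$ on the unit ball, and put
$$ S_h(z,\xi) \coloneqq Q(\xi) + \chi(\xi/R) P_h(z,\xi). $$
The functions $P_h$ and their gradients are uniformly bounded. So for large $R$, neither $S_h(z,\cdot)$ nor $Q+P_h(z,\cdot)$ has a critical point with $|\xi| \geq R$, and (iii) persists. Property (i) is clear, and (ii) follows from \eqref{short} because $\max(h-\tilde h) \geq 0$.
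\end{proof}

\section{A minimax value}\label{minimax-sec}

Fix $\mu \geq 1$, $\nu>0$, a family $\mathcal{H}$ as in Lemma \ref{gen}, and $h \in \mathcal{H}$. Write $S = S_h$, and define two functions on $X \coloneqq \C^2 \times V^2$ by
\begin{align*}
\F(z,w,\xi,\eta) &\coloneqq S(z,\xi) - \mu S(w,\eta) - \frac\nu2 |z-w|^2, \\
\G(z,w,\xi,\eta) &\coloneqq Q(\xi) - \mu S(w,\eta) - \frac\nu2 |z-w|^2 .
\end{align*}
Thus $\G \leq \F$. By Lemma \ref{gen}(iii), the critical points of $\F$ correspond to pairs $(\sigma,\tau)$ of orbits for which $(\sigma(0),\sigma(1),\tau(0),\tau(1))$ is a $(\mu,\nu)$-trapezoid, and the critical value is
\begin{equation}\label{value}
\Action_h(\sigma) - \mu \Action_h(\tau) - \frac\nu2|z-w|^2.
\end{equation}
Likewise, the critical values of $\G$ are the numbers $-\mu \Action_h(\tau)$ with $\tau$ a closed orbit.

We record a compactness property. Suppose that $\nabla \F \to 0$ along a sequence in $X$. Since $S-Q$ has bounded gradient, $\xi$, $\eta$ and $z-w$ stay bounded. Either a subsequence converges to a critical point, or $z \to \infty$. In the second case $\F$ eventually agrees with $Q(\xi)-\mu Q(\eta) - \frac\nu2|z-w|^2$ near the points of the sequence, so $\xi$, $\eta$, $z-w$ and $\F$ all tend to zero. The same holds for $\G$.

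\begin{lemma}[Deformation]\label{deform}
Let $0<a<a'<b$. If $\F$ has no critical value in $[a',b]$, then some smooth map $X \to X$ fixes $\{\F \leq a\}$ pointwise and sends $\{\F \leq b\}$ into $\{\F \leq a'\}$. The same holds for $\G$.
\end{lemma}

\begin{proof}
By the compactness property, $|\nabla \F|$ is bounded away from zero on $\{a' \leq \F \leq b\}$. Let $\psi \colon \R \to [0,1]$ be smooth, equal to $0$ on $(-\infty,a]$ and to $1$ on $[a',\infty)$. The vector field $-\psi(\F)\nabla\F$ grows at most linearly, and its flow at a large time is the required map.
\end{proof}

Let $Y \coloneqq \C^2 \times V$, and define $Z_0 \colon Y \to X$ by
$$ Z_0(z,w,\eta) \coloneqq (z,w,\sqrt{2\mu}\,\eta_-,\eta). $$
From $S \geq Q$ we get
\begin{equation}\label{gz}
\G \circ Z_0 \leq -\mu|\eta|^2 - \frac\nu2|z-w|^2 .
\end{equation}
The difference $\F - \G$ is at most $\max h$ and vanishes for large $z$. Hence $\F \circ Z_0 \leq \max h$ everywhere, and $\F \circ Z_0 \leq 0$ outside a compact set.

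\begin{definition}[Minimax value]
A \emph{competitor} is a smooth map $Z \colon Y \to X$ equal to $Z_0$ outside a compact set. We define
$$ \Minimax(h,\nu) \coloneqq \inf_Z\ \sup_Y\ \F \circ Z, $$
where $Z$ ranges over all competitors.
\end{definition}

\begin{lemma}\label{critical}
We have $\Minimax(h,\nu) \leq \max h$. If $\Minimax(h,\nu)$ is positive, it is a critical value of $\F$.
\end{lemma}

\begin{proof}
For the first claim take $Z=Z_0$. The positive critical values form a closed subset of $(0,\infty)$ by the compactness property. If the second claim failed, we could therefore compose a nearly optimal competitor with a map from Lemma \ref{deform}, and obtain a competitor whose supremum is less than $\Minimax(h,\nu)$.
\end{proof}

To bound the minimax value from below, we use the following property of the functions $S(z,\cdot)$.

\begin{definition}[Spanning]\label{span-def}
Let $G \colon V \to \R$ satisfy $G \geq Q$, and let $t<0$ and $s \in \R$. We say that $G$ \emph{spans} $(t,s)$ if there are a compact manifold with boundary $M$, of dimension $\dim V_-$, and a smooth map $\omega \colon M \to V$ such that
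\begin{itemize}
\item[(i)] $G \circ \omega \leq s$ on $M$, and $G \circ \omega \leq t$ on $\partial M$;
\item[(ii)] the component $\omega_- \colon M \to V_-$ has odd degree over $0$, meaning that regular values near $0$ have an odd number of preimages.
\end{itemize}
\end{definition}

The parity in (ii) is well defined, because $Q \circ \omega < 0$ and hence $\omega_- \neq 0$ on $\partial M$. It is unchanged by homotopies that keep the image of $\partial M$ in $\{Q<0\}$. Note also that if $G$ spans $(t,s)$, then so does every function between $Q$ and $G$.

\begin{proposition}[Transport]\label{transport}
Suppose that all closed orbits of $h$ have non-negative action, and that $\Minimax(h,\nu) < c$, where $c>0$. Let $z,w \in \C$, and put $E \coloneqq 2c + \frac\nu2|z-w|^2$. If $S(w,\cdot)$ spans $(t,s)$ and $\mu t + E<0$, then $S(z,\cdot)$ spans $(\mu t+E, \mu s+E)$.
\end{proposition}

\begin{proof}
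Choose a competitor $Z_1$ with $\F \circ Z_1 \leq c$. By \eqref{gz} and $\G \leq \F$, both $Z_0$ and $Z_1$ take values in $\{\G \leq c\}$, and $\G$ is bounded above on the linear homotopy between them. By hypothesis $\G$ has no positive critical values. Composing the linear homotopy with a map from Lemma \ref{deform}, we obtain a smooth homotopy $(Z_u)_{0 \leq u \leq 1}$ from $Z_0$ to $Z_1$, constant outside a compact subset of $Y$, with
\begin{equation}\label{homotopy}
\G \circ Z_u \leq 3c/2 \quad \text{for all } u.
\end{equation}
Let $\Xi_u \colon Y \to V$ be the $\xi$-component of $Z_u$, and let $\Pi_u \colon Y \to Y$ consist of the $(z,w,\eta)$-components. Then $\Pi_0$ is the identity, and all the $\Pi_u$ are the identity outside a fixed compact set.

Let $\omega \colon M \to V$ show that $S(w,\cdot)$ spans $(t,s)$. For a small vector $v = (v_1,v_2,v_3) \in Y$, consider the compact set
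$$ N \coloneqq \{ (u,y,x) \in [0,1] \times Y \times M : \Pi_u(y) = (z,w,\omega(x)) + v \}. $$
By Sard's theorem, applied on each boundary stratum, for almost every $v$ this is a manifold with corners of dimension $\dim M+1$. Its faces are $N_0$, $N_1$ and $N_\partial$, given by $u=0$, $u=1$ and $x \in \partial M$ respectively. Define $\Xi \colon N \to V$ by $\Xi(u,y,x) \coloneqq \Xi_u(y)$.

If $v$ is small enough, then \eqref{homotopy} gives
$$ Q(\Xi) \leq \frac{3c}{2} + \mu S(w+v_2,\omega(x)+v_3) + \frac\nu2|z-w+v_1-v_2|^2 \leq \mu t+E < 0 $$
on $N_\partial$. So $\Xi_-$ does not vanish on $N_\partial$, and the preimage under $\Xi_-$ of a generic point near $0$ is a compact $1$-manifold with boundary in $N_0 \cup N_1$. Hence the restrictions of $\Xi_-$ to $N_0$ and $N_1$ have the same degree modulo $2$. The face $N_0$ is a copy of $M$, on which $\Xi_- = \sqrt{2\mu}\,(\omega+v_3)_-$. Both degrees are therefore odd for small $v$.

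On $N_1$ we use $\F \circ Z_1 \leq c$ instead. As $S$ is uniformly Lipschitz in its first variable, for small $v$ this gives
$$ S(z,\Xi) \leq \mu S(w,\omega(x)) + E. $$
The right-hand side is at most $\mu s+E$ on $N_1$, and at most $\mu t+E$ on $\partial N_1 = N_1 \cap N_\partial$. Thus $\Xi|_{N_1}$ is the required map.
\end{proof}

\section{Proof of the main result}\label{proof-sec}

Fix $\mu \geq 1$, $\nu>0$, and a Jordan curve $\gamma$, oriented anticlockwise. No regularity of $\gamma$ is assumed until the end of this section. Choose a point inside $\gamma$ and a point of $\gamma$ nearest to it. After a similarity these are $0$ and $1$, so $\gamma$ encloses $B(0,1)$ and passes through $1$. Set
$$ d \coloneqq \min\left(\frac{1}{10}, \frac{1}{(50\nu)^2}\right), \qquad z_* \coloneqq 1-4d. $$
By the Jordan curve theorem there is a closed disc $\overline{B}(o,\rho)$ in the exterior of $\gamma$ with $|o-1|<d$. Put $\alpha \coloneqq d^{3/2}/2$ and $\beta \coloneqq \pi\rho^2/8$. We have $\nu|z_*-o|^2 \leq 25\nu d^2 \leq \alpha$, so we can fix a natural number $k$ with
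\begin{equation}\label{k-def}
\nu|z_*-o|^2 \leq \alpha, \qquad \nu|z_*-o|^2 < k\beta.
\end{equation}
Finally, put
$$ c \coloneqq \frac{\min(\alpha,\beta)}{4k\mu^k}, \qquad \eps_0 \coloneqq \min\left(c,\ d,\ \frac{\nu}{4\mu(1+\nu)}\right). $$

Call a smooth anticlockwise Jordan curve \emph{admissible} if $\overline{B}(0,1-d)$ lies in its interior and $\overline{B}(o,\rho)$ in its exterior. By stability of winding numbers, every smooth Jordan curve close enough to $\gamma$ in the uniform norm is admissible. The point of the next proposition is that its bounds are uniform over such curves.

\begin{proposition}[A trapezoid of intermediate action]\label{smooth}
Let $\Omega$ be the interior of an admissible curve. There are anticlockwise arcs $\sigma,\tau \colon [0,1] \to \partial\Omega$, each making at most one circuit, such that $(\sigma(0),\sigma(1),\tau(0),\tau(1))$ is a $(\mu,\nu)$-trapezoid and, with $z,w$ as in \eqref{trap},
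\begin{equation}\label{window}
\frac{\eps_0}{8} \leq \Area(\sigma) - \mu\Area(\tau) - \frac\nu2|z-w|^2 \leq |\Omega| - \frac{\eps_0}{8}.
\end{equation}
\end{proposition}

We begin by constructing the twist. By the smooth Schoenflies and disc theorems, there is a diffeomorphism $\Phi$ from $\overline\Omega$ to a closed disc centred at $0$ which is the identity on $\overline{B}(0,1-d)$. For $\zeta \in \overline\Omega$, let $A(\zeta)$ be the area of $\{ |\Phi| \leq |\Phi(\zeta)| \}$. Then $A$ is smooth, has no critical point other than $0$, equals $\pi|\zeta|^2$ on $\overline{B}(0,1-d)$, and equals $|\Omega|$ on $\partial\Omega$. Since $|\{A \leq a\}| = a$, the coarea formula shows that the flow of $i\nabla A$ goes once anticlockwise around each level curve in unit time.

Let $0<\delta<|\Omega|-\pi(1-d)^2$. Choose smooth non-increasing functions $\theta_0, b \colon [0,|\Omega|] \to [0,1]$ such that $\theta_0=1$ on $[0,|\Omega|-\delta]$ and $\theta_0=0$ near $|\Omega|$, while $b=1$ on $[0,1/8]$ and $b=0$ on $[1/4,|\Omega|]$. For $0 \leq \eps \leq \eps_0$, put $\theta_\eps \coloneqq \theta_0 - \eps b$ and
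$$ h_\eps(\zeta) \coloneqq \int_{A(\zeta)}^{|\Omega|} \theta_\eps(a)\, da \quad (\zeta \in \Omega), $$
extended by zero outside $\Omega$. An orbit of $h_\eps$ in $\Omega$ follows the flow of $i\nabla A$ for the time $\theta_\eps(A) \in [0,1]$. In particular, all closed orbits have non-negative action. An orbit that is not closed lies either in the \emph{core} $\{A \leq 1/4\}$, which is contained in $B(0,0.3)$, or in the \emph{collar} $\{A \geq |\Omega|-\delta\}$, which is disjoint from $B(0,0.9)$. Writing $J \coloneqq h_0(0)$, we have
\begin{equation}\label{height}
\pi(1-d)^2 \leq J \leq |\Omega|, \qquad \max h_\eps \leq J - \eps/8.
\end{equation}

Next we squeeze $h_\eps$ between two radial Hamiltonians.

\begin{lemma}[Barriers]\label{barriers}
There are Hamiltonians $h_-, h_+$, with $h_- \leq h_\eps \leq h_+$ for all $0 \leq \eps \leq \eps_0$, such that
\begin{itemize}
\item[(i)] every orbit of $h_-$ with midpoint $z_*$ has action greater than $\alpha$;
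\item[(ii)] $h_+$ vanishes near $o$, and no orbit of $h_+$ with midpoint $o$ has action in $[-\beta,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h_-(\zeta) \coloneqq g(\pi|\zeta|^2)$, where $-1 \leq g' \leq 0$, $g'=-1$ on $[0,\pi(1-3d)^2]$, and $g=0$ on $[\pi(1-2d)^2,\infty)$. On $B(0,1-2d)$, the bounds \eqref{height} and $\eps \leq d$ give
$$ h_\eps \geq J - A - \eps/4 \geq \pi(1-2d)^2 - A \geq h_-, $$
so $h_- \leq h_\eps$ everywhere. Consider an orbit of $h_-$ with midpoint $z_*$. If its radius is at most $1-3d$, it is a full circle, and by Example \ref{radial} its action is at least $\pi(1-3d)^2 > \alpha$. Otherwise it is an anticlockwise arc of less than a full turn, whose chord is at distance $1-4d$ from the origin. The circular segment that it bounds contains a triangle of height at least $d$ and half-base at least $\sqrt{(1-3d)^2-(1-4d)^2} \geq \sqrt{d}$. Its action is then at least $d^{3/2}>\alpha$. This proves (i).

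For (ii), let $a_0 \coloneqq \pi\rho^2$. Choose an integer $K$ with $Ka_0/4 \geq J$, and then $a_1 > 2K(a_0+1)$ such that $\pi|\zeta-o|^2 \leq a_1$ on $\Omega$. Let $h_+(\zeta) \coloneqq g(\pi|\zeta-o|^2)$, where now $g$ is smooth, non-negative and compactly supported, and
\begin{itemize}
\item $g=0$ on $[0,a_0/2]$;
\item $g'$ increases from $0$ to $K$ on $[a_0/2,3a_0/4]$, and equals $K$ on $[3a_0/4,a_1]$;
\item $g'$ decreases from $K$ to $0$ on $[a_1,a_1+1]$, and is non-positive afterwards.
\end{itemize}
On $\Omega$ we have $h_+ \geq Ka_0/4 \geq h_\eps$. The constant orbit at $o$ has action $0$. Any other orbit with midpoint $o$ lies on a circle $\pi|\zeta-o|^2=a$ with $g'(a) \in \frac12+\Z$, and has action $g(a)-ag'(a)$ by Example \ref{radial}. If $a_0/2 \leq a \leq 3a_0/4$, then convexity gives $g(a) \leq (a-a_0/2)g'(a)$, so the action is at most $-a_0/4<-\beta$. If $a_1 \leq a \leq a_1+1$, the action is at least
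$$ K(a_1-a_0) - (a_1+1)\left(K-\tfrac12\right) > 0. $$
If $a>a_1+1$, then $g'(a)<0$ and the action is again positive.
\end{proof}

From now on $\mathcal{H}$ is the convex hull of $0, h_0, h_{\eps_0}, h_-, h_+$. It contains every $h_\eps$.

\begin{lemma}[Lower bound]\label{lower}
For $0 \leq \eps \leq \eps_0$ we have $\Minimax(h_\eps,\nu) \geq c$.
\end{lemma}

\begin{proof}
Write $S = S_{h_\eps}$. Any function of the form $G = S_h(z,\cdot)$ equals $Q$ outside a compact set. So if it has no critical value in an interval $[a,a']$, its negative gradient flow carries $\{G \leq a'\}$ into $\{G \leq a\}$ in finite time. We use this twice.

First, $S(o,\cdot)$ spans $(-\beta,0)$. Indeed, $G \coloneqq S_{h_+}(o,\cdot)$ equals $Q$ near the origin, so a small ball in $V_-$ shows that $G$ spans $(t,0)$ for some $t<0$. By Lemma \ref{barriers}(ii), the negative gradient flow pushes the boundary of this ball into $\{G \leq -\beta\}$. Hence $G$ spans $(-\beta,0)$, and so does $S(o,\cdot) \leq G$.

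Second, $S(z_*,\cdot)$ does not span $(t,\alpha)$ for any $t<0$. Otherwise the smaller function $G \coloneqq S_{h_-}(z_*,\cdot)$ would span $(t,\alpha)$, by means of some map $\omega$. By Lemma \ref{barriers}(i), the negative gradient flow of $G$ deforms $\omega$ into a map with values in $\{G<0\} \subset \{Q<0\}$, keeping the boundary in this set throughout. Such a map has degree zero, a contradiction.

Now suppose that $\Minimax(h_\eps,\nu)<c$. Put $\Sigma \coloneqq \sum_{j=1}^k \mu^{j-k}$; since $\mu \geq 1$, we have $\Sigma \geq 1$ and $\mu^k\Sigma \geq k$. Divide the segment from $o$ to $z_*$ by points $o=z_0,z_1,\dots,z_k=z_*$ with $|z_j-z_{j-1}| = \mu^{j-k}|z_*-o|/\Sigma$. Define
$$ s_0 \coloneqq 0, \qquad s_j \coloneqq \mu s_{j-1} + 2c + \frac\nu2|z_j-z_{j-1}|^2, \qquad t_j \coloneqq s_j - \mu^j\beta. $$
Then
$$ s_k \leq 2ck\mu^k + \frac{\nu|z_*-o|^2}{2\Sigma}, $$
so \eqref{k-def} and the choice of $c$ give $s_k \leq \alpha$ and $s_k<\mu^k\beta$. As $\mu^{-j}s_j$ increases with $j$, all of $t_0,\dots,t_k$ are negative. Starting from the first claim and applying Proposition \ref{transport} $k$ times, we find that $S(z_j,\cdot)$ spans $(t_j,s_j)$ for each $j$. For $j=k$ this contradicts the second claim.
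\end{proof}

\begin{lemma}\label{collar}
Let $h = h_\eps$ with $0 \leq \eps \leq \eps_0$. At any critical point of $\F$ with value at least $c$, we have $z \neq w$, and both orbits lie in the collar.
\end{lemma}

\begin{proof}
If $z=w$, the two orbits are the same closed orbit $\sigma$, and \eqref{value} equals $(1-\mu)\Action_h(\sigma) \leq 0$. So $z \neq w$, and each orbit lies in the core or the collar.

Suppose that one of them lies in the core. It falls short of a full circle by an angle of at most $2\pi\eps$, so its endpoints are within $2\eps$ of each other. By \eqref{trap}, the trapezoid has diameter at most $2\mu\eps(1+1/\nu) \leq 1/2$, so the other orbit lies in the core too. In the core we have $J-A-\eps/4 \leq h \leq J-A$, and an orbit has signed area between $(1-\eps)A$ and $A$. Both actions therefore lie in $[J-\eps/2,J]$. Then \eqref{value} is at most $J-\mu(J-\eps/2) \leq \eps/2<c$, a contradiction.
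\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Take $h = h_{\eps_0}$. By Lemmas \ref{critical} and \ref{lower} and \eqref{height}, the function $\F$ has a critical value in $[c,|\Omega|-\eps_0/8]$. By Lemma \ref{collar}, the two orbits lie in the collar, where $0 \leq h \leq \delta$. Now let $\delta \to 0$. Each orbit follows the fixed vector field $i\nabla A$ for a time in $[0,1]$, so along a subsequence both converge in $C^1$ to anticlockwise arcs of $\partial\Omega$ making at most one circuit. The claim follows on passing to the limit in \eqref{trap} and \eqref{value}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\gamma_j$ be as in Definition \ref{liouville}, with interiors $\Omega_j$. For large $j$ these curves are admissible. Proposition \ref{smooth} gives arcs $\sigma_j, \tau_j$, which we view as restrictions of $\gamma_j$ to subintervals of $[0,2]$ of length at most $1$. Pass to a subsequence along which the endpoints of these intervals converge. The trapezoids then converge to a $(\mu,\nu)$-trapezoid with vertices on $\gamma$, and it remains to show that it is not degenerate.

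Suppose that it is. Since $\gamma$ is injective, the lengths of the two intervals tend to integers $l,l' \in \{0,1\}$. The signed areas of two complementary arcs of $\gamma_j$ add up to $|\Omega_j|$. Hence \eqref{small} gives
$$ \Area(\sigma_j) = l|\Omega_j|+o(1), \qquad \Area(\tau_j) = l'|\Omega_j|+o(1). $$
The middle expression in \eqref{window} is then $(l-\mu l')|\Omega_j|+o(1)$. But $l-\mu l'$ is either equal to $1$ or at most $0$, which contradicts \eqref{window}.
\end{proof}

\section{A winding number criterion}\label{wind-sec}

For a path $\sigma$ and a point $x$ not on it, let $\Ang_\sigma(x)$ be the total change in the argument of $\sigma - x$, divided by $2\pi$. The difference $\wind_\sigma - \Ang_\sigma$ is the contribution of the chord. It is at most $1/2$ in absolute value, and its $L^1$ norm on any fixed disc tends to zero with the length of the chord. Also, $\wind_\sigma$ vanishes outside the convex hull of $\sigma$.

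We approximate $\gamma$ by level curves of the Riemann map, as is done in \cite{ai2} under a hypothesis on the lengths of radial arcs. Here we use instead that winding is harmonic.

\begin{proposition}\label{harmonic}
A Jordan curve of measure zero that satisfies condition (ii) of Theorem \ref{main} is Liouville regular.
\end{proposition}

\begin{proof}
Let $\Omega$ be the interior of the curve $\gamma$, and let $\Delta$ be a disc containing $\overline\Omega$. By Carath\'eodory's theorem, a Riemann map extends to a homeomorphism $\varphi \colon \overline{B}(0,1) \to \overline\Omega$. Put $\gamma_r(t) \coloneqq \varphi(re^{2\pi it})$. Both the hypothesis and the conclusion are invariant under reparameterisation, so we may assume that $\gamma = \gamma_1$. The $\gamma_r$ with $0<r<1$ are smooth Jordan curves, and converge uniformly to $\gamma$ as $r \to 1$.

For $x \in \Delta$ not on $\gamma$, let $2\pi u_x(\zeta)$ be a continuous branch of the argument of
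$$ \varphi(\zeta)-x \quad \text{if } x \notin \Omega, \qquad\qquad \frac{\varphi(\zeta)-x}{\zeta-\varphi^{-1}(x)} \quad \text{if } x \in \Omega. $$
These functions of $\zeta$ are holomorphic in the unit disc, and continuous and non-vanishing on its closure. So $u_x$ is harmonic and continuous up to the boundary. For $0<r \leq 1$ define
$$ U_{r,s,t}(x) \coloneqq u_x(re^{2\pi it}) - u_x(re^{2\pi is}). $$
By the Poisson formula, $U_{r,s,t}$ is an average of the functions $U_{1,s+v,t+v}$ over $v \in \R/\Z$, with a weight independent of $x$. Hence
\begin{equation}\label{poisson}
\|U_{r,s,t}\|_{L^1(\Delta)} \leq \sup_v \|U_{1,s+v,t+v}\|_{L^1(\Delta)}.
\end{equation}

Let $\sigma = \gamma_r|_{[s,t]}$ with $0 \leq t-s \leq 1/2$. The difference $\Ang_\sigma(x) - U_{r,s,t}(x)$ vanishes for $x \notin \Omega$. For $x \in \Omega$ it is $1/2\pi$ times the angle swept out by the circular arc $\varphi^{-1} \circ \sigma$ as seen from $\varphi^{-1}(x)$. It is thus bounded by $1$, and tends to zero uniformly on compact subsets of $\Omega$ as $r \to 1$ and $t-s \to 0$. Taking the chord into account, we conclude that
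$$ \|\wind_\sigma - U_{r,s,t}\|_{L^1(\Delta)} \to 0 $$
in this limit, uniformly in $s$, and with $r=1$ allowed. By the hypothesis, the right-hand side of \eqref{poisson} therefore tends to zero with $t-s$. It follows that $\Wind(\gamma_r|_{[s,t]}) \to 0$ as $r \to 1$ and $t-s \to 0$. Since $|\Area| \leq \Wind$, this gives \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
If the curve has measure zero, combine Proposition \ref{harmonic} with part (i). If it has positive measure, then it contains a similar copy of every finite set, by the Lebesgue density theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
If $\sigma$ is an arc of a graph and $x$ is not on it, then one of the two vertical rays from $x$ misses $\sigma$, so $|\Ang_\sigma(x)|<1$. A short arc $\sigma$ of our curve consists of at most two such pieces. Hence $|\wind_\sigma| \leq 2$, so $\Wind(\sigma) \leq 2\pi \operatorname{diam}(\sigma)^2$, and Theorem \ref{main}(ii) applies.
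\end{proof}

For a path $\sigma$, let $\Var_2(\sigma)$ be the supremum of $\sum_j |\sigma(t_{j+1})-\sigma(t_j)|^2$ over all partitions of its domain. To have finite $2$-variation means that this quantity is finite. For general paths it does not control the signed area, but for injective ones it does.

\begin{lemma}\label{two-var}
Every injective path $\sigma$ satisfies $\Wind(\sigma) = O(\Var_2(\sigma))$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $\ell$ be the diameter of $\sigma$, so that $\ell^2 \leq \Var_2(\sigma)$. Let $\varrho(x)$ be the distance from $x$ to the nearer endpoint of $\sigma$. Below, $r$ ranges over the integer powers of $2$. Let $N(r)$ be the largest number of non-overlapping subarcs of $\sigma$ of diameter at least $r/10$ contained in $\{r/4 \leq \varrho \leq 2r\}$. These regions are disjoint for values of $r$ that differ by a factor of at least $16$, so
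\begin{equation}\label{count}
\sum_r r^2N(r) = O(\Var_2(\sigma)).
\end{equation}

Suppose that $r/2 \leq \varrho(y) \leq r$, and that $x,x' \in B(y,r/10)$ are not on $\sigma$. We claim that
\begin{equation}\label{step}
|\Ang_\sigma(x) - \Ang_\sigma(x')| \leq 2N(r)+1.
\end{equation}
The closure of $B(y,r/5)$ contains neither endpoint, so $\sigma$ meets this disc in crosscuts. At most $N(r)$ of them meet $B(y,r/10)$. Replace each of those by an arc of the boundary circle with the same endpoints. A crosscut and such an arc form a Jordan curve, so each replacement changes $\Ang(x)$ and $\Ang(x')$ by at most $1$. The new path misses the segment from $x$ to $x'$. Thus $(\zeta-x)/(\zeta-x')$ avoids the negative real axis as $\zeta$ runs along it, and the two new angles differ by at most $1$. This proves \eqref{step}.

Now let $x \notin \sigma$ with $\varrho(x) \leq \ell$. Follow a ray from $x$ that is perpendicular to the line through the endpoints and points away from that line, stopping when $\varrho=2\ell$. At the stopping point $|\Ang_\sigma| \leq 1$. Along the ray $\varrho$ increases and is at least the distance travelled. So the part where $r/2 \leq \varrho \leq r$ has length at most $r$, and is covered by a chain of $O(1)$ overlapping discs $B(y,r/10)$ as above. As an arc has empty interior, each overlap contains points not on $\sigma$. Summing \eqref{step}, we get
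$$ |\wind_\sigma(x)| \leq |\Ang_\sigma(x)| + \frac12 = O\Bigl( \sum_{\varrho(x) \leq r \leq 4\ell} (1+N(r)) \Bigr) $$
wherever the left-hand side is defined. Finally, $\wind_\sigma$ vanishes where $\varrho>\ell$, and $|\{\varrho \leq r\}| \leq 2\pi r^2$. Integrating in $x$ and using \eqref{count} gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
For a continuous path of finite $2$-variation, $\Var_2(\gamma|_{[s,t]})$ is a continuous function of $(s,t)$ that vanishes when $s=t$; see \cite[Proposition 5.8]{fv}. By Lemma \ref{two-var}, condition (ii) holds.
\end{proof}

\section{Arbitrary curves}\label{all-sec}

To prove Theorem \ref{all} we follow the idea of Greene and Lobb \cite{gl-measure}: the rate at which the minimax value varies with the shape is controlled by the size of the inscribed trapezoids. We now write $\F_\nu$ for $\F$. Clearly $\Minimax(h,\nu)$ is non-increasing in $\nu$.

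\begin{lemma}\label{rate}
Let $0<\nu_1<\nu_2$ and $H>0$, and suppose that $m \coloneqq \Minimax(h,\nu_2)$ is positive. If no $\F_\nu$ with $\nu_1 \leq \nu \leq \nu_2$ has a critical point with $|z-w| \geq H$, then
$$ \Minimax(h,\nu_1) \leq m + 2H^2(\nu_2-\nu_1). $$
\end{lemma}

\begin{proof}
The compactness property of Section \ref{minimax-sec} holds uniformly for $\nu \in [\nu_1,\nu_2]$. Together with the bound $|\nabla_z\F_\nu| \geq \nu_1|z-w| - \sup|\nabla_z S|$, it shows that $|\nabla\F_\nu|/|z-w|$ is bounded away from zero on $\{|z-w| \geq H\}$. Let $\psi \colon \R \to [0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The vector field
$$ W_\nu \coloneqq \psi\left(\frac{|z-w|}{H}\right) \psi\left(\frac{2\F_\nu}{m}\right) \frac{|z-w|^2}{2}\, \frac{\nabla\F_\nu}{|\nabla\F_\nu|^2} $$
is smooth and grows at most linearly. Along a solution of $dx/d\nu = W_\nu(x)$ we have $\frac{d}{d\nu}\F_\nu(x) \geq -2H^2$ whenever $\F_\nu(x) \geq m$. Hence the flow map $\Psi$ from time $\nu_2$ back to time $\nu_1$ satisfies
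$$ \F_{\nu_1} \circ \Psi \leq \max(\F_{\nu_2},m) + 2H^2(\nu_2-\nu_1). $$
As $\Psi$ fixes $\{\F_{\nu_1} \leq 0\}$ pointwise, it takes competitors to competitors, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Carry out the construction of Section \ref{proof-sec} with $\nu=\nu_0$. For an admissible curve and a choice of $\delta$, put $m(\nu) \coloneqq \Minimax(h_0,\nu)$. By Lemma \ref{lower}, $m(\nu) \geq c$ for $0<\nu \leq \nu_0$. We claim that
\begin{equation}\label{drop}
m(\nu_0) \leq J - \frac{\eps_0}{8}, \qquad \lim_{\nu \to 0} m(\nu) = J.
\end{equation}

All the $h_\eps$ agree near the collar. So by Lemmas \ref{critical}, \ref{lower} and \ref{collar}, each $\Minimax(h_\eps,\nu_0)$ is a critical value of the function $\F_{\nu_0}$ formed from $h_0$. These critical values form a null set by Sard's theorem, while $\Minimax(h_\eps,\nu_0)$ is continuous in $\eps$ by Lemma \ref{gen}(ii). It is therefore constant, and the first claim in \eqref{drop} follows from Lemma \ref{critical} and \eqref{height}.

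For the second claim, $m(\nu)$ is a positive critical value, so it comes from two orbits of $h_0$ that are not closed. They lie in $\Omega$, and by \eqref{trap} their chords shrink to zero as $\nu \to 0$. Along a subsequence they converge to closed orbits of $h_0$, and every such orbit has action $0$ or $J$. So the monotone limit of $m(\nu)$ belongs to $\{0,J,-\mu J,(1-\mu)J\}$. Being positive, it equals $J$.

Choose $H>0$ with $2H^2\nu_0 \leq \eps_0/16$, and let $D \coloneqq \operatorname{diam}(\gamma)+1$. Let $K$ be the compact set of $\nu \in [0,\nu_0]$ for which \eqref{trap} has a solution with all four points on $\gamma$ and $|z-w| \geq H$. Let $U \supset K$ be a finite union of relatively open subintervals of $[0,\nu_0]$. By compactness, $\gamma$ has a neighbourhood of diameter less than $D$ that contains no solution with $|z-w| \geq H$ and $\nu \in [0,\nu_0] \setminus U$. Choose the admissible curve and $\delta$ so that the collar lies in this neighbourhood.

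Every orbit of $h_0$ that is not closed lies in the collar. Hence $\F_\nu$ has no critical point with $|z-w| \geq D$, and for $\nu \notin U$ it has none with $|z-w| \geq H$. Applying Lemma \ref{rate} on the intervals making up $U$ and its complement, and using \eqref{drop}, we obtain
$$ \frac{\eps_0}{8} \leq 2H^2\nu_0 + 2D^2|U|. $$
Thus $|U| \geq \eps_0/(32D^2)$. As $U$ was arbitrary, the same bound holds for $|K|$, and $K \setminus \{0\}$ is the required set.
\end{proof}

\begin{remark}\label{remains}
By Theorem \ref{main}(ii), a counterexample to Conjecture \ref{tpp} must spiral very tightly. For some $\kappa>0$, it must contain arcs of arbitrarily small diameter $\ell$ that wind at least $\kappa\ell^{-2}$ times around some point. Such arcs do occur, for instance in the spiral $t \mapsto t^{-1/2}e^{it}$, $t \geq 1$, which has finite $p$-variation for every $p>2$. So our criterion does not reach beyond the exponent $2$. Proposition \ref{smooth} still applies to smooth approximations of a curve containing such arcs. What we have not been able to exclude is that the trapezoids it provides shrink to a point, with their action carried by the spirals.
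\end{remark}

\end{document}
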